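\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\A{\mathbf A}
\newcommand\B{\mathbf B}
\newcommand\K{\mathbf K}
\newcommand\V{\mathbf V}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\lev{\mathfrak l}
\newcommand\I{\mathrm I}
\newcommand\Nm{\mathrm N}
\newcommand\gen[1]{\langle #1\rangle}
\newcommand\tr{^{\mathsf T}}
\DeclareMathOperator\Adj{Adj}
\DeclareMathOperator\Ima{Im}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\diag{diag}

\title{Projective modules over polynomial rings, monic inversion\\
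and bases in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Quillen--Suslin theorem with polynomial bounds. Let $P$ be an
idempotent $n\times n$ matrix of degree $d$ in $m$ variables over a field or a
principal ideal domain. Its image has a basis of degree $(nd)^{O(1)}$, whatever
the number of variables. If $P$ has a straight-line program of size $s$, the
basis has one of size $(snd)^{O(1)}$, and over any field this program can be
found in randomized polynomial time. Earlier bounds were exponential in $m$.
We also obtain polynomial bounds over every B\'ezout domain, that is, in the
theorem of Lequain and Simis. These results rest on a version of Horrocks'
monic inversion theorem in which, over an arbitrary commutative ring, the basis
is computed by one program of polynomial size and polynomial degree, without
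tests or divisions.
\end{abstract}

\section{Introduction}

Rings are commutative. Nothing is assumed about the ring called $\A$. The ring
called $\B$ is a B\'ezout domain, with field of fractions $\K$.

We measure a computation by its size and by its degree. A \emph{program} is a
straight-line program with operations $+,-,\times$. Its \emph{size} is the
number of its inputs, constants and operations. Inputs and constants have
\emph{formal degree} $1$; formal degrees are added in a product, and their
maximum is taken in a sum. A \emph{p-construction} is a family of programs with
constants $0,\pm1$, indexed by integer parameters (sizes of matrices, lengths
of lists, degree bounds), which have polynomial size and polynomial formal
degree and can be written down in polynomial time. Polynomials in a bounded
number of auxiliary variables are represented by their coefficients.

We say that an object is \emph{constructed} if it is obtained from the data by
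a p-construction. A relation $u\in\gen{u_1,\dots,u_N}$ is given, or constructed,
together with its coefficients. Products of polynomially many matrices,
determinants and adjugates \cite{Ber}, and division with remainder by a monic
polynomial are p-constructions. We may run polynomially many p-constructions
side by side, and we may compose a bounded number of them. A recursion of
polynomial length is allowed when it is linear, as in the following example.

\begin{lemma}\label{powers}
From an integer $k\ge1$ and a relation $\sum_{i=1}^Na_ic_i=1$ one constructs a
relation $\sum_ib_ic_i^k=1$.
\end{lemma}
\begin{proof}
Put $u_i=a_ic_i$ and $s_j=u_1+\dots+u_j$. For $j\ge2$ the binomial formula gives
$s_j^{jk}=\alpha_js_{j-1}^{(j-1)k}+\beta_ju_j^k$, with $\alpha_j,\beta_j$ binary
forms in $s_{j-1},u_j$. With $\beta_1=1$ we get
$1=\sum_j\alpha_N\cdots\alpha_{j+1}\beta_ju_j^k$.
\end{proof}

Diaz-Toca, Gonzalez-Vega, Lombardi and Quitt\'e \cite{DGLQ} decide whether a
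finitely presented module is projective with polynomially many ring operations
and ideal membership tests. If it is, they compute a generalized inverse of the
presentation matrix, and hence an idempotent matrix whose image is isomorphic
to the module. Over $\B[x_1,\dots,x_m]$ the module is then free. This is due to
Quillen \cite{Qui} and Suslin \cite{Sus} when $\B$ is principal, and to Lequain
and Simis \cite{LS} in general. What remains is to find a basis.

Over fields this problem has a long history \cite{FG,LSt,Can,LY}. The closest
result is that of Almeida, Blaum, D'Alfonso and Solern\'o \cite{ABDS}. For an
idempotent $n\times n$ matrix of degree $d$ over an infinite perfect field,
given by a program of size $s$, they compute bases of the image and the kernel
in time $(ms)^{O(1)}(nd)^{O(m)}$. Over B\'ezout rings, the lack of an algorithm
was pointed out in \cite{DGLQ}. A constructive proof has since been found
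\cite{ELY,LQ}, but we know of no complexity bound for it.

Our main results follow. The constants in $O(\cdot)$ are absolute, and
$n,d\ge2$.

\medskip\noindent
{\bf Theorem \ref{bounds}}
{\it Let $P\in\B[x_1,\dots,x_m]^{n\times n}$ be idempotent of degree $\le d$,
computed by a program of size $s$ with constants in $\K$. There is
$C\in\mathrm{GL}_n(\B[x_1,\dots,x_m])$ with $C^{-1}PC=\diag(\I_r,0)$ such that
$C$ and $C^{-1}$ have degree $(snd)^{O(1)}$ and are computed by a program of
size $(snd)^{O(1)}$ with constants in $\K$. If $\B$ is a field, a principal
ideal domain or a valuation domain, the degree is $(nd)^{O(1)}$.}

\medskip\noindent
{\bf Theorem \ref{algo}}
{\it Over any field such a program is found by a Monte Carlo algorithm with
$(snd)^{O(1)}$ operations. Over $\ZZ$, if $P$ is given by its monomials, it is
found in Monte Carlo time polynomial in $d$ and the bit length of the input.
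Over any explicit B\'ezout domain a conjugating matrix is found
deterministically with $(nd)^{O(m)}$ operations.}

\medskip
In particular, over a field or over $\ZZ$, a unimodular row of length $n$ and
degree $\le d$ which has a B\'ezout identity of degree $\le d$ can be completed
in degree $(nd)^{O(1)}$ (Corollary \ref{simple}). So the exponential degrees in
the effective Quillen--Suslin theorem come from the Nullstellensatz alone.

Both theorems are deduced from the following form of the monic inversion
theorem of Horrocks, Quillen and Suslin \cite{Hor,Qui,Sus}.

\medskip\noindent
{\bf Theorem \ref{horrocks}}
{\it Let $P,S,T$ be matrices over $\A[X]$ and let $g\in\A[X]$ be monic, with
$P^2=P$, $ST=gP$ and $TS=g\,\I_r$. One p-construction, the same for all rings,
computes from their coefficients matrices $U,V$ over $\A[X]$ with $UV=P$ and
$VU=\I_r$.}

\medskip
We have not tried to optimize the exponents, which are large. The proof of
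Theorem~\ref{horrocks} has two halves. Section \ref{secmonic} treats the primes
with large residue field, by a form of Gauss's lemma. Section \ref{secsmall}
treats the others, by the adjoint $M\mapsto M^\circ$ that \cite{DGLQ} derives
from Mulmuley's rank algorithm \cite{Mul}. Other sources are listed in Section
\ref{secearlier}.

\section{Explicit identities}

\subsection{Substitutions and norms}

\begin{lemma}\label{subst}
If $\Phi$ is computed by a program, then
$\Phi(u)-\Phi(u')=\sum_i(u_i-u_i')\,\Phi_i(u,u')$, where the $\Phi_i$ have a
program of polynomial size and of no greater formal degree.
\end{lemma}
\begin{proof}
Follow the program, using $ab-a'b'=(a-a')b+a'(b-b')$.
\end{proof}

So congruences modulo an ideal may be substituted into a p-construction, and the
resulting congruences are again constructed.

Let $\rho\in\A[X]$ be monic. We write $\Nm_\rho(\phi)$ for the determinant of
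multiplication by $\phi$ on $\A[X]/\gen\rho$. By applying the adjugate to $1$
one constructs
\begin{equation}\label{norm}
\Nm_\rho(\phi)\in\gen{\rho,\phi}.
\end{equation}

\subsection{Gauss's lemma with certificates}

A polynomial $\phi\in\A[y]$ is \emph{primitive} if its coefficients are
comaximal. It is given together with a linear form $\lambda$ such that
$\lambda(\phi)=1$. We let $\lambda$ vanish on the monomials beyond the degree
bound for $\phi$.

\begin{lemma}\label{leftinv}
From a primitive $\phi$ of degree $\le q$ and an integer $N$, one constructs an
$\A$-linear map $\Lambda:\A[y]_{\le N+q}\to\A[y]_{\le N}$ such that
$\Lambda(\phi v)=v$ whenever $\deg v\le N$.
\end{lemma}
\begin{proof}
Put $\Lambda_0=\lambda$ and
\[
\Lambda_k(w)=\lambda\Bigl(w(z)+(y-z)\,\Lambda_{k-1}
\Bigl(\frac{\phi(z)w(y)-\phi(y)w(z)}{y-z}\Bigr)\Bigr),
\]
where $\Lambda_{k-1}$ acts on the variable $y$ and $\lambda$ on the variable
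$z$. The values of $\Lambda_k$ have degree $\le k$. If $w=\phi v$ with
$\deg v\le k$, the fraction is $\phi(y)\phi(z)\frac{v(y)-v(z)}{y-z}$. By
induction the argument of $\lambda$ is $\phi(z)v(y)$, so $\Lambda_k(w)=v$. The
recursion is linear. Take $\Lambda=\Lambda_N$.
\end{proof}

\begin{lemma}\label{detprim}
Let $\Phi\in\A[y]^{a\times a}$ have degree $\le q$, and put $N=aq$. Suppose given
a linear map $\Lambda:\A[y]^a_{\le N+q}\to\A[y]^a_{\le N}$ with
$\Lambda(\Phi v)=v$ for $\deg v\le N$. Then one constructs a linear form with
value $1$ on $\det\Phi$.
\end{lemma}
\begin{proof}
Work over $\A[\varepsilon]/\gen{\varepsilon^{a+1}}$. Put $E_i=\diag(\I_i,0)$,
$D_i=\det(\Phi+\varepsilon E_i)$ and $v_i=\Adj(\Phi+\varepsilon E_i)e_{i+1}$.
Then $D_{i+1}=D_i+\varepsilon\,e_{i+1}\tr v_i$. Applying $\Lambda$ to
$(\Phi+\varepsilon E_i)v_i=D_ie_{i+1}$ gives
\[
v_i=\sum\nolimits_{j=0}^a(-\varepsilon\Lambda E_i)^j\,\Lambda(D_ie_{i+1}).
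\]
So $D_{i+1}$ is the image of $D_i$ under a linear operator constructed from
$\Lambda$. The product of these $a$ operators sends $\det\Phi$ to
$\det(\Phi+\varepsilon\I)$, whose coefficient of $\varepsilon^ay^0$ is $1$.
\end{proof}

\begin{proposition}\label{gauss}
A product of primitive polynomials is primitive. If $\rho\in\A[X]$ is monic and
$\phi\in\A[X][y]$ is primitive over $\A[X]$, then $\Nm_\rho(\phi)\in\A[y]$ is
primitive. In both cases the linear form is constructed.
\end{proposition}
\begin{proof}
For a product, compose the maps that Lemma \ref{leftinv} gives for the factors.
For the norm, apply Lemma \ref{leftinv} over $\A[X]/\gen\rho$, and then Lemma
\ref{detprim} to the matrix of multiplication by $\phi$.
\end{proof}

\subsection{Patching and gluing}

For idempotent matrices we write $P\sim P'$ if we have $A,B$ with $AB=P$ and
$BA=P'$. Such relations are composed by multiplying the matrices. We say that
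$\delta$ \emph{trivializes} $P$ if we have $U,V$ with $UV=\delta P$ and
$VU=\delta\,\I_r$. The next lemma is Quillen patching \cite{Qui}, with a count.

\begin{lemma}\label{patch}
Let $P$ be idempotent over $\A[x]=\A[x_1,\dots,x_m]$, and let
$\delta_1,\dots,\delta_N\in\A$ be comaximal elements which trivialize $P$. If
all the given matrices have degree $\le D$, then $P\sim P(0)$ by matrices of
degree $\le2ND$. These have programs of size polynomial in $N$ and in the size
of programs for the data. For $m=1$ they are constructed.
\end{lemma}
\begin{proof}
Take one triple $\delta,U,V$ and put $x'=x+\delta^2z$. Lemma \ref{subst} gives
$U(x')=U(x)+\delta^2U'$ and $V(x')=V(x)+\delta^2V'$, where $U',V'$ have degree
$\le D$ and vanish at $z=0$. Put
\[
A=P(x)+\delta\,U'V(x),\qquad B=P(x)+\delta\,U(x)V'.
\]
Then $\delta A=U(x')V(x)$ and $\delta B=U(x)V(x')$. Hence $AB-P(x')$ and
$BA-P(x)$ are killed by $\delta^2$. They vanish at $z=0$, so they vanish when
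$z$ is replaced by $\delta^2z$. This proves $P(x+\delta^4z)\sim P(x)$. By Lemma
\ref{powers} write $\sum a_i\delta_i^4=1$, and put
$s_j=\sum_{i\le j}a_i\delta_i^4$. Compose the relations
$P(s_jx)\sim P(s_{j-1}x)$.
\end{proof}

The following formula glues a projective module to a free one. It is checked by
block multiplication.

\begin{lemma}\label{glue}
Suppose that $\alpha\theta+\beta g=1$ and
\[
\hat P^2=\theta\hat P,\quad \hat PS=\theta S,\quad T\hat P=\theta T,\quad
ST=g\hat P,\quad TS=g\theta\,\I_r .
\]
Put
\[
P'=\begin{pmatrix}\alpha\hat P&\beta S\\ \alpha T&\beta g\I_r\end{pmatrix},\quad
\iota=\begin{pmatrix}\hat P\\T\end{pmatrix},\quad
\pi=(\alpha\hat P\ \ \beta S),\quad
\iota'=\begin{pmatrix}S\\g\I_r\end{pmatrix},\quad
\pi'=(\alpha T\ \ \beta g\I_r).
\]
Then $P'$ is idempotent, $P'\iota=\iota$, $\pi P'=\pi$, and
\[
\iota\pi=\theta P',\qquad\pi\iota=\hat P,\qquad
\iota'\pi'=gP',\qquad\pi'\iota'=g\,\I_r .
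\]
\end{lemma}

\section{Modules made free by a monic polynomial}\label{secmonic}

In this section and the next, the data are matrices $P,S,T$ over $\A[X]$, of
sizes $n\times n$, $n\times r$, $r\times n$ and of degree $\le d$, and a monic
$g$ of degree $e\le d$, with $r\ge1$ and
\begin{equation}\label{data}
P^2=P,\qquad ST=gP,\qquad TS=g\,\I_r .
\end{equation}
Since $g$ is a nonzerodivisor, $PS=S$ and $TP=T$.

Put $F=\A[X]^r$ and $\cL=\Ima T$, so that $gF\subset\cL\subset F$. For $v\in F$
let $\sigma(v)$ be the quotient of $Sv$ by $g$. The restriction of $\sigma$ to
$\cL$ is the inverse of $T:\Ima P\to\cL$. The formula
\begin{equation}\label{varpi}
\varpi(v)=v-\bigl((v-T\sigma(v))\bmod g\bigr)
\end{equation}
defines an $\A$-linear projection of $F$ onto $\cL$ which changes only the terms
of degree $<e$.

\subsection{Frames}

\begin{definition}
A \emph{frame} is an $n\times(r-1)$ matrix $R$ with $PR=R$. We write $\lev(R)$
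for the ideal of those $\phi$ for which there is a matrix $L$ with
$LR=\phi\,\I_{r-1}$. An element of $\lev(R)$ is given together with such an $L$.
\end{definition}

By Cramer's rule, $\det(LR)\in\lev(R)$ for every $(r-1)\times n$ matrix $L$.

\begin{proposition}\label{frame}
From a frame $R$ and $\delta\in\lev(R)\cap\A$, one constructs matrices showing
that $\delta^{r^2+r}$ trivializes $P$.
\end{proposition}
\begin{proof}
On $F/gF\simeq F_{<e}$ the map $\varpi$ is an idempotent $E_0$ with image
$\cL/gF$. So $\cL/gF$ and $F/\cL$ are finitely generated projective
$\A$-modules. Let $\chi'$ and $\chi$ be the characteristic polynomials of $X$
acting on them. If $M$ is multiplication by $X$ on $F/gF$, then
$\chi'=\det(E_0(X\I-M)E_0+\I-E_0)$, and $\chi$ is given by the same formula with
$\I-E_0$ in place of $E_0$. We have $\chi\chi'=g^r$, so exact division by $\chi$
or by $\chi'$ is a p-construction.

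Write $\cD_r$ for the ideal of minors of order $r$. The Fitting ideal of the
$\A[X]$-module $F/\cL$ is $\cD_r(T)=\gen\chi$. The product of a maximal minor of
$S$ and one of $T$ is a minor of $gP$. Hence $\chi\cD_r(S)\subset\gen{g^r}$,
and so $\cD_r(S)\subset\gen{\chi'}$.

Let $LR=\delta\I$. Define a row $\alpha$ and a column $\beta$ of cofactors by
$\alpha v=\det(TR\,|\,v)$ and $w\beta=\det\binom{LS}{w}$. The entries of
$\alpha T$ lie in $\cD_r(T)$ and those of $S\beta$ lie in $\cD_r(S)$. So we can
put $\ell=\alpha T/\chi$ and $u=S\beta/\chi'$. Then $\ell R=0$, $Lu=0$, and the
Binet--Cauchy formula gives
\[
\ell u=g^{1-r}\alpha\beta=g^{1-r}\det(LSTR)=\delta^{r-1}.
\]
Thus $U=(R\,|\,u)$ and $V=\binom{\delta^{r-1}LP}{\delta\ell}$ satisfy $PU=U$,
$VP=V$ and $VU=\delta^r\I_r$.

For $r\times r$ matrices, $AB=c\I$ implies $c^r(BA-c\I)=0$. Apply this with
$A=VS$, $B=TU$ and $c=g\delta^r$, and multiply by $S$ on the left and $T$ on the
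right. After cancelling $g$ we get $\delta^{r^2}(UV-\delta^rP)=0$. The required
matrices are $U$ and $\delta^{r^2}V$.
\end{proof}

For $r=1$ the empty frame and $\delta=1$ give $P\sim\I_1$. In Propositions
\ref{first} and \ref{second} we therefore take $r\ge2$. We use the
$r\times(r-1)$ matrices $J_0=\binom{\I_{r-1}}0$ and $J_1=\binom0{\I_{r-1}}$.

\subsection{A first frame, depending on a parameter}

\begin{proposition}\label{first}
One constructs a frame $R$ over $\A[X,y]$ and a primitive polynomial
$\gamma\in\A[y]$ which lies in $\lev(R)$.
\end{proposition}
\begin{proof}
With $N=2d+1$ and $q=N(r-1)$, put
\[
R=P(X)S(y)J_0+g(X)S(X)\,(X^NJ_0+y^NJ_1).
\]
We show that $\lev(R)$ contains a monic $\rho\in\A[X]$, and also a polynomial
$\phi\in\A[X][y]$ which is primitive over $\A[X]$. Then $\gamma=\Nm_\rho(\phi)$
will do, by \eqref{norm} and Proposition \ref{gauss}.

\emph{The monic polynomial.} We have
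\[
T(X)R=T(X)S(y)J_0+g(X)^2(X^NJ_0+y^NJ_1),
\]
and the first term has total degree $<N$. Put
$\mu_i=\det(J_i\tr T(X)R)\in\lev(R)$ for $i=0,1$. These polynomials have total
degree at most $\nu=(2e+N)(r-1)$, and degree at most $q$ in $y$. The matrices
$J_0\tr J_1$ and $J_1\tr J_0$ are strictly triangular. So the parts of degree
$\nu$ of $\mu_0$ and $\mu_1$ are $X^\nu$ and $X^{\nu-q}y^q$.

The polynomials $Y^\nu\mu_i(1/Y,z/Y)$ therefore reduce to $1$ and $z^q$ at
$Y=0$. Their Sylvester determinant in $z$, taken in degrees $(q,q)$, lies in the
ideal they generate. It is a polynomial in $Y$ with constant term $\pm1$. Put
$Y=1/X$ and $z=y/X$, and multiply by a power of $X$. Up to sign, this gives
$\rho$.

\emph{The primitive polynomial.} Put $W=P(X)P(y)+(\I-P(X))(\I-P(y))$. At $y=X$
we have $W=\I$, so $\det W$ is primitive over $\A[X]$. So is $g(y)$. Since
$WS(y)=P(X)S(y)$, the element
\[
\phi_1=\det\bigl(J_0\tr\,T(y)\Adj(W)\,R\bigr)\in\lev(R)
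\]
is congruent to $(g(y)\det W)^{r-1}$ modulo $g(X)$. By Proposition \ref{gauss},
a combination of its coefficients has the form $1-g(X)b(X)$. The coefficient of
$y^q$ in $\mu_1$ is $g(X)^{2r-2}$, which is comaximal with $1-gb$ by a geometric
sum. Take $\phi=\mu_1+y^{q+1}\phi_1$.
\end{proof}

Let $D\ge1$ be the resulting bound for $\deg\gamma$. If $\A$ contains $D+1$
elements with invertible differences, the values of $\gamma$ at these elements
are comaximal. Proposition \ref{frame} and Lemma \ref{patch} then give
$P\sim P(0)$. The next section removes this hypothesis.

\section{Small residue fields and generalized inverses}\label{secsmall}

\subsection{Simulating tests for zero}

For $c\in\A$ put $\omega(c)=\prod_{i=1}^D(1-c^i)$, and write
$\omega(c)=1-c\,c^\bullet$ with $c^\bullet$ a polynomial in $c$. The Vandermonde
determinant of $1,c,\dots,c^D$ divides $(c\,\omega(c))^{D^3}$. As $\gamma$ is
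primitive, Cramer's rule constructs
\begin{equation}\label{vand}
(c\,\omega(c))^{D^3}\in\gen{\gamma(1),\gamma(c),\dots,\gamma(c^D)}.
\end{equation}
We can therefore afford to compute modulo elements of the form $c\,\omega(c)$.

\begin{definition}
In this section, $u\equiv v$ means that one constructs elements $a_i,c_i$ with
$u-v=\sum_ia_ic_i\,\omega(c_i)$. For matrices and polynomials this is understood
coefficient by coefficient.
\end{definition}

Thus $c\,\omega(c)\equiv0$ and $\omega(c)^2\equiv\omega(c)$: the element
$\omega(c)$ acts as the truth value of ``$c=0$''. Each proof below consists of a
bounded number of rounds. In each round, polynomially many congruences are
substituted into p-constructions, as Lemma \ref{subst} allows. Long inductions
are handled by the next lemma.

A list $\cC'$ is \emph{deduced} from a list $\cC$ if one constructs a list
$c_1,\dots,c_N$ containing $\cC'$, together with relations
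$c_j^k\in\gen{\cC,c_1,\dots,c_{j-1}}$, where $k\ge1$ is polynomially bounded.
Polynomially many deductions can be chained by concatenating their lists.

\begin{lemma}\label{deduce}
Let $\cC'$ be deduced from $\cC$. If $\kappa c\equiv0$ for all $c\in\cC$, then
$\kappa c\equiv0$ for all $c\in\cC'$.
\end{lemma}
\begin{proof}
Replace each $c_j$ by $\kappa c_j$. Then $c_j^k$ is congruent to a combination
of $c_1,\dots,c_{j-1}$. Put $\pi_j=\omega(c_1)\cdots\omega(c_j)$. For all $j$ at
once we get $\pi_{j-1}c_j^k\equiv0$, and so
\[
\pi_{j-1}-\pi_j=\pi_{j-1}c_jc_j^\bullet\equiv\pi_{j-1}(c_jc_j^\bullet)^k\equiv0 .
\]
Summing gives $1\equiv\pi_N$. Hence $c_j\equiv c_j\pi_N\equiv0$.
\end{proof}

\subsection{A triangular projection}

Let $Q=\diag(t,\dots,t^a)$. Following \cite{DGLQ}, for an $a\times a$ matrix $M$
over $\A[t,1/t]$ put $M^\circ=Q^{-1}M\tr Q$, so that
$M^\circ_{ij}=t^{j-i}M_{ji}$. We shall take the orthogonal projection onto a
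direct summand for the form $Q$, and let $t$ tend to infinity.

\begin{proposition}\label{echelon}
From an idempotent $E\in\A^{a\times a}$ one constructs $\Pi\in\A^{a\times a}$
with
\[
E\Pi=\Pi,\qquad\Pi E\equiv E,\qquad\Pi_{ij}\equiv0\quad(i>j).
\]
\end{proposition}
\begin{proof}
In a deduction, a Laurent polynomial or matrix stands for the list of its
coefficients.

\emph{Step 1.} Let $v=\sum v_kt^k$ and $w=\sum w_kt^k$ be vectors with $Ev=v$
and $E^\circ v=E^\circ w$. Then $E\tr Qv=E\tr Qw$, and so
$v_k\tr Qv=v_k\tr Qw$. The coefficient of $t^{k+j}$ in this identity is
\[
\sum\nolimits_iv_{k,i}\,v_{k+j-i,i}=\sum\nolimits_iv_{k,i}\,w_{k+j-i,i}.
\]
It expresses $v_{k,j}^2$ as a combination of the $v_{k',i}$ with $(k',i)>(k,j)$
lexicographically and of the $w_{k',i}$ with $k'\ge k$. Therefore, for every
$\nu$,
\begin{equation}\label{mul}
(v_k)_{k>\nu}\ \text{ is deduced from }\ (w_k)_{k>\nu}.
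\end{equation}

\emph{Step 2.} Put $\Theta=E+E^\circ-\I$ and $\Delta=\det\Theta$. We have
$\Theta^\circ=\Theta$ and
\begin{equation}\label{theta}
E^\circ\Theta=E^\circ E=\Theta E,\qquad
(\I-E^\circ)\Theta=-(\I-E^\circ)(\I-E).
\end{equation}
Let $u$ be a vector. Apply \eqref{mul} to $v=Eu$ and $w=\Theta u$. Apply it
also, for the idempotent $\I-E$, to $v=(\I-E)u$ and $w=-\Theta u$. This shows
that $u$ is deduced from $\Theta u$.

Write $\det(\varepsilon\I+\Theta)=\sum\chi_k\varepsilon^k$ and
$\Adj(\varepsilon\I+\Theta)=\sum C_k\varepsilon^k$. Then
$\Theta C_k=\chi_k\I-C_{k-1}$, with $C_{-1}=C_a=0$. So $C_k$ is deduced from
$\chi_k$ and $C_{k-1}$. The identity
$\det(\chi_{k+1}\I-C_k)=\Delta\det C_{k+1}$ shows that $\chi_{k+1}^a$ is deduced
from $\Delta$ and $C_k$. Taking its coefficients by decreasing degree,
$\chi_{k+1}$ is deduced from $\chi_{k+1}^a$. All these lists are constructed
directly from $E$. As $\chi_0=\Delta$ and $\chi_a=1$, their concatenation shows
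that $1$ is deduced from $\Delta$.

\emph{Step 3.} In particular the coefficients of $\Delta$ are comaximal, so
$\Delta$ is a nonzerodivisor. By \eqref{theta}, the matrix $N=E\Adj\Theta$ is
then equal to $(\Adj\Theta)E^\circ$, and
\[
N^\circ=N,\qquad EN=N,\qquad NE=\Delta E,\qquad E^\circ N=\Delta E^\circ .
\]
Write $N=\sum N_\nu t^\nu$ and $\Delta=\sum\Delta_\nu t^\nu$, with
$|\nu|\le a^2$. Put $\kappa_\nu=\prod_{k>\nu}\omega(\Delta_k)$, and let $\kappa$
be the product of all the $\omega(\Delta_k)$. Step 2 and Lemma \ref{deduce} give
$\kappa\equiv0$. Applying \eqref{mul} to the columns of $N$ and of $\Delta\I$
gives in the same way $\kappa_\nu N_k\equiv0$ for $k>\nu$. Define
\[
\Pi=\sum\nolimits_\nu\kappa_\nu\,\Delta_\nu^\bullet\,N_\nu .
\]
Then $E\Pi=\Pi$ and $\Pi E=\sum(\kappa_\nu-\kappa_{\nu-1})E=(1-\kappa)E\equiv E$.
Finally $N^\circ=N$ reads $(N_\nu)_{ij}=(N_{\nu+i-j})_{ji}$. So
$\kappa_\nu(N_\nu)_{ij}\equiv0$ when $i>j$.
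\end{proof}

\subsection{A second frame}

\begin{proposition}\label{second}
One constructs a frame $R$ and $\delta\in\lev(R)\cap\A$ with $\delta\equiv1$.
\end{proposition}
\begin{proof}
Order the monomials $X^ke_i$ of $F$ lexicographically by $(k,i)$. Dots will
denote a combination of smaller monomials. Let $E$ be the matrix of $\varpi$ on
$F_{\le d}$, of size $a=r(d+1)$, and take $\Pi$ from Proposition \ref{echelon}.
Then
\[
\Pi(X^ke_i)\in\cL,\qquad \Pi(X^ke_i)\equiv\eta_{k,i}X^ke_i+\cdots
\]
where the $\eta_{k,i}$ are the diagonal entries. From $\Pi^2=\Pi E\Pi\equiv\Pi$
we get $\eta_{k,i}^2\equiv\eta_{k,i}$. From $X^{d-e}ge_i\in\cL$ we get
$\eta_{d,i}\equiv1$.

\emph{Step 1: generators.} For fixed $i$, the elements
$\zeta_{l,i}=\eta_{l,i}\prod_{k<l}(1-\eta_{k,i})$ are orthogonal idempotents up
to congruence. For $0\le k\le d+1$ put
\[
u_i=\sum_{l\le d}\zeta_{l,i}\,\Pi(X^le_i)\in\cL,\qquad
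w_{k,i}=\sum_{l\le\min(k,d)}\zeta_{l,i}X^{k-l}.
\]
Then
\begin{equation}\label{lead}
w_{k,i}u_i\equiv\eta'_{k,i}X^ke_i+\cdots,\qquad\text{where}\quad
1-\eta'_{k,i}=\prod_{l\le\min(k,d)}(1-\eta_{l,i}).
\end{equation}
Let $\Psi$ be the endomorphism of $F_{\le d}$ which sends $X^ke_i$ to the part of
degree $\le d$ of $w_{k,i}u_i$. So $\Psi(X^ke_i)\equiv w_{k,i}u_i\in\cL$, and
hence $E\Psi\equiv\Psi$.

Put $\Gamma=(\I-\Psi)E$. Then $E\Gamma\equiv\Gamma$, so $\Pi\Gamma\equiv\Gamma$.
The matrix $\Gamma\Pi=(\I-\Psi)\Pi$ is congruent to a strictly triangular one,
because $(1-\eta'_{k,i})\eta_{k,i}\equiv0$. Hence
$\Gamma^{a+1}\equiv(\Gamma\Pi)^a\Gamma\equiv0$, and
\[
\Psi E\sum\nolimits_{j\le a}\Gamma^j
\equiv E(\I-\Gamma)\sum\nolimits_{j\le a}\Gamma^j\equiv E .
\]
The columns of $T$ are fixed by $E$, so they are congruent to values of $\Psi$.
With $U_0=(u_1|\cdots|u_r)$, we have thus constructed a matrix $V_0$ over
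$\A[X]$ such that $T\equiv U_0V_0$.

\emph{Step 2: a left inverse.} Put $U_1=\sigma(U_0)$, so that $TU_1=U_0$. Then
$U_0(V_0U_1-\I)\equiv0$. Also $\det U_0\,\det(V_0S)\equiv\det(TS)=g^r$. Hence
$g^r(V_0U_1-\I)\equiv0$, and division by $g^r$ gives $V_0U_1\equiv\I$.

\emph{Step 3: the frame.} Let $H$ have columns $w_{d+1,j}e_j+e_{j+1}$ for
$1\le j<r$. The matrix $J_1\tr H$ is unitriangular, so one constructs $H'$ with
$H'H=\I$. By \eqref{lead}, column $j$ of $U_0H$ is congruent to a vector $v_j$
which is exactly of the form $X^{d+1}e_j+\cdots$. The vector $\varpi(v_j)$ has
the same form, lies in $\cL$, and is still congruent to that column.

Let $R$ have columns $\sigma(\varpi(v_j))$. This is a frame, and $R\equiv U_1H$.
The ideal $\lev(R)$ contains $\rho=\det(J_0\tr TR)$, which is monic of degree
$(d+1)(r-1)$. It also contains $\phi=\det(H'V_0R)\equiv1$. Take
$\delta=\Nm_\rho(\phi)$.
\end{proof}

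\subsection{The monic inversion theorem}

\begin{theorem}\label{horrocks}
From data \eqref{data} over any commutative ring, one constructs matrices $U,V$
over $\A[X]$ with $UV=P$ and $VU=\I_r$.
\end{theorem}
\begin{proof}
We may assume $r\ge2$. Proposition \ref{second} gives
$1\in\gen{\delta,\,(c_i\,\omega(c_i))_i}$. By Lemma \ref{powers} and
\eqref{vand}, one constructs $1\in\gen{\delta,\,(\gamma(c_i^j))_{i,j}}$. Each
generator lies in the ideal of a frame, by Proposition \ref{second} or by
specializing $y$ in Proposition \ref{first}. Proposition \ref{frame}, Lemma
\ref{powers} and Lemma \ref{patch} now construct
\begin{equation}\label{ext}
P\sim P(0).
\end{equation}

To obtain freeness, substitute $X=(Z^2-Z+1)/Z$ and put
\[
\theta=Z^{2d},\quad\hat P=\theta P,\quad\hat S=Z^dS,\quad
\hat T=Z^{d+e}T,\quad\hat g=Z^eg .
\]
These are polynomial in $Z$. Moreover $\hat g$ is monic and $\hat g(0)=1$, so a
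geometric sum gives $\alpha\theta+\beta\hat g=1$. Lemma \ref{glue} yields an
idempotent $P'(Z)$, and $(P',\iota',\pi',\hat g)$ are again data of the form
\eqref{data}. We have $P'(1)\sim P(1)$ because $\theta(1)=1$, and
$P'(0)\sim\I_r$ because $\hat g(0)=1$. Applying \eqref{ext} to $P$ and to $P'$
gives
\[
P\sim P(0)\sim P(1)\sim P'(1)\sim P'(0)\sim\I_r .\qedhere
\]
\end{proof}

\section{Computing a basis over a polynomial ring}

Now let $P\in\B[x]^{n\times n}$, with $x=(x_1,\dots,x_m)$, be idempotent of
degree $\le d$. It is computed by a program of size $s$. Programs may now use
constants from $\K$. We may assume that the rank $r$ satisfies $0<r<n$. Since
$\B$ is a B\'ezout domain, Hermite reduction gives $U_0,V_0$ over $\B$ with
$U_0V_0=P(0)$ and $V_0U_0=\I_r$.

\subsection{A basis near infinity}

\begin{lemma}\label{cramer}
Let $\Phi$ be a $p\times q$ matrix of rank $k$ over a polynomial ring $\B[\xi]$.
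With a new variable $t$, let $W$ and $W'$ be the $k\times p$ and $q\times k$
matrices with entries $t^{ij}$. Then $\Delta=\det(W\Phi W')$ is nonzero. The gcd
$b$ of its coefficients divides all the coefficients of $\Adj(W\Phi W')W\Phi$.
\end{lemma}
\begin{proof}
Let $A$ be a $p\times k$ matrix of rank $k$ over a field. Then $\det(WA)\ne0$,
as in \cite{GR}. Indeed, the minor of $W$ on columns $\beta_1<\dots<\beta_k$ is
monic of degree $\sum i\beta_i$. Among the sets of rows $\beta$ on which $A$ has
a nonzero minor, an echelon form shows that one is largest in every coordinate.
So the Binet--Cauchy sum has a unique term of highest degree.

Let $\mathfrak m$ be a maximal ideal of $\B$. The localization of $\B[\xi]$ at
$\mathfrak m[\xi]$ is a valuation ring. Over it the Smith form gives $\Phi=AMA'$,
where $M$ is $k\times k$ and $A,A'$ have rank $k$ over the residue field. In
$\Delta=\det(WA)\,\det M\,\det(A'W')$ the outer factors are primitive in $t$. So
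$\Delta\neq0$ and $b$ is associated to $\det M$, which divides every minor of
order $k$ of $\Phi$. As this holds for all $\mathfrak m$, the element $b$
divides the coefficients of these minors. The entries of $\Adj(W\Phi W')W\Phi$
are combinations of these minors over $\ZZ[t]$.
\end{proof}

Thus $C=(W\Phi W')^{-1}W\Phi$ has the primitive denominator $\Delta/b$. Since
$\Phi$ has rank $k$, we have $\Phi=\Phi W'C$ with $\Phi W'$ injective, and
$\I-W'C$ is a projection onto $\Ker\Phi$.

We use the lemma twice, so we let $\xi=(\xi_1,\dots,\xi_{m+2})$ include two new
variables, on which $P$ does not depend. Put $\hat P=Y^dP(\xi/Y)$.

\begin{proposition}\label{infinity}
There are matrices $S,T$ and a polynomial $g$ over $\B[\xi,Y]$ such that
\[
ST=g\hat P,\qquad TS=gY^d\,\I_r,\qquad
\gamma(\xi):=g(\xi,0)\ \text{ is primitive}.
\]
They have degree $(nd)^{O(1)}$ and a program of size $(snd)^{O(1)}$.
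\end{proposition}
\begin{proof}
Let $\V$ be the ring obtained from $\B[\xi]$ by inverting the primitive
polynomials. Let $\cM$ be the $\V$-module of the $v\in\V[Y]^n$ of degree $\le d$
with $\hat Pv=Y^dv$. It is the kernel of a matrix acting on coefficient vectors,
so Lemma \ref{cramer} gives a projection onto it. Let $G(Y)$ be the matrix of
the columns of this projection, read as elements of $\V[Y]^n$. Any matrix $G'$
with columns in $\cM$ equals $G\,[G']$, where $[G']$ is its matrix of
coefficients.

Apply Lemma \ref{cramer} to $G(0)$, with its denominator cleared. We get
$G(0)=G(0)W'C$ with $G(0)W'$ injective. Put $S=GW'$. Then $G-SC=YG'$, and the
columns of $G'$ lie in $\cM$. With $M=[G']$ this reads $G(\I-YM)=SC$. The
columns of $\hat P$ also lie in $\cM$. Put
\[
g=\det(\I-YM),\qquad T=C\Adj(\I-YM)\,[\hat P].
\]
Then $ST=g\hat P$, and $g=1$ at $Y=0$. The matrix $S$ is injective and
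$\hat PS=Y^dS$. So $S$ has $r$ columns and $TS=gY^d\I_r$.

A common denominator $\gamma_0$ of $S,T,g$ is a product of polynomially bounded
powers of the two primitive denominators. Multiply $S$ and $T$ by $\gamma_0$,
and $g$ by $\gamma_0^2$. The results are constructed from the homogeneous
components of $P$, the two new variables and two constants $1/b$. These
components have a program of size $O(sd^2)$. The parameters of the construction
are polynomial in $n$ and $d$, which gives both bounds.
\end{proof}

\subsection{Trivializing along a curve}

A \emph{curve} is an element $c\in\B[Z]^{m+2}$. Let $D=(nd)^{O(1)}$ bound
$\deg\gamma$. For a prime number $p$ put $f_p=1+Z+\dots+Z^{p-1}$.

\begin{proposition}\label{curve}
Let $c$ be a curve of degree $<p-1$, and suppose that
$b=\Nm_{f_p}(\gamma(c))\in\B$ is nonzero. Then a power of $b$ trivializes $P$
over $\B[x]$. The exponent and the degrees of the matrices are $(pnd)^{O(1)}$,
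and the matrices have a program of size $(psnd)^{O(1)}$.
\end{proposition}
\begin{proof}
Put $f=f_p$ and $\A=\B[1/b][x]$. In Proposition \ref{infinity} substitute
\[
Y=f^2,\qquad\xi=(1-f)\,c+f\cdot(x,0,0),
\]
and put $\theta=f^{2d}$. Modulo $f$ we have $g=\gamma(c)$. So $b\in\gen{f,g}$ by
\eqref{norm}, and $b^{2d}\in\gen{\theta,g}$. The hypotheses of Lemma \ref{glue}
hold over $\A[Z]$, since the matrix identities hold before the substitution. We
obtain $P',\iota,\pi$. At $Z=0$ we have $\theta=1$ and $\hat P=P(x)$, so
$P'(0)\sim P$.

As $\deg_Z\xi<\deg_ZY$, we have $\hat P=\theta P(0)$ up to terms of lower degree
in $Z$. Hence, with $G_1=V_0\hat PU_0$, the polynomial $g_1=\det G_1$ is monic
in $Z$. Put $S_1=\iota U_0$ and $T_1=\Adj(G_1)V_0\pi$. Then $T_1S_1=g_1\I_r$,
$P'S_1=S_1$ and $T_1P'=T_1$. The rank of $P'$ is $r$, because $P'(0)\sim P$. It
follows over the field of fractions that $S_1T_1=g_1P'$.

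Theorem \ref{horrocks} gives $P'\sim\I_r$ over $\A[Z]$. Putting $Z=0$ gives
$P\sim\I_r$ over $\A$. The parameters of this p-construction are the matrix
sizes and the degrees in $Z$. They are $(pnd)^{O(1)}$, independently of $m$. Its
inputs lie in $b^{-2d}\B[x]$, have degree $(nd)^{O(1)}$ in $x$, and have a
program of size $(psnd)^{O(1)}$. Its formal degree is polynomial, and this
bounds both the degree in $x$ of the output and the power of $b$ in its
denominator.
\end{proof}

We choose curves by the Schwartz--Zippel lemma \cite{Sch}, in this form. Let
$\gamma\neq0$ have degree $\le D$ over a domain, and let $a\ne0$ lie in the
domain. If $c$ is a uniformly random curve of degree $<\ell$ with coefficients
in $\{0,a\}$, then
\begin{equation}\label{sz}
\Pr[\gamma(c)=0]\le D/2^\ell .
\end{equation}

\begin{lemma}\label{curves}
Let $2^\ell>D$. There are $(snd)^{O(1)}$ curves $c_j$ of degree $<\ell$ such that
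the coefficients of all the $\gamma(c_j)$ together are comaximal. Two curves
suffice if $\B$ is principal, and one if $\B$ is local.
\end{lemma}
\begin{proof}
If $\B$ is local, apply \eqref{sz} over the residue field. If $\B$ is principal,
put $\B_0=\B$. In general let $\B_0$ be the subring generated by the
coefficients of $\gamma$. It lies in the field generated by the constants of a
program for $\gamma$. So $\B_0$ is noetherian of Krull dimension
$k\le(snd)^{O(1)}$. We find $k+1$ curves over $\B_0$.

Call a prime of $\B_0$ \emph{bad} if, modulo this prime, $\gamma$ is nonzero but
vanishes on all the curves chosen so far. There are finitely many minimal bad
primes $\mathfrak p_i$. Choose $a_i\notin\mathfrak p_i$ lying in all the others.
By \eqref{sz} there is a curve with coefficients in $\{0,a_i\}$ on which
$\gamma$ is nonzero modulo $\mathfrak p_i$. Take the sum of these curves as the
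next curve. Then no $\mathfrak p_i$ remains bad. So after $j$ steps every bad
prime has height $\ge j$, and after $k+1$ steps none is left. Since $\gamma$ is
primitive over $\B$, the lemma follows.
\end{proof}

\subsection{Bounds on degree and size}

\begin{theorem}\label{bounds}
There is $C\in\mathrm{GL}_n(\B[x])$ with $C^{-1}PC=\diag(\I_r,0)$ such that $C$
and $C^{-1}$ have degree $(snd)^{O(1)}$ and a program of size $(snd)^{O(1)}$. If
$\B$ is a field, a principal ideal domain or a valuation domain, the degree is
$(nd)^{O(1)}$.
\end{theorem}
\begin{proof}
Take the curves of Lemma \ref{curves}, with $\ell$ minimal, and the first
$D\ell+1$ primes $p>\ell$. By Euclid's algorithm the $f_p$ are pairwise
comaximal in $\ZZ[Z]$. Modulo any maximal ideal of $\B$, some $\gamma(c_j)$ is a
nonzero polynomial of degree $\le D\ell$, so it is coprime to some $f_p$. The
elements $\Nm_{f_p}(\gamma(c_j))$ are therefore comaximal.

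Apply Proposition \ref{curve} to the nonzero ones, and then Lemmas \ref{powers}
and \ref{patch}. We get $P\sim P(0)\sim\I_r$, say $UV=P$ and $VU=\I_r$, with the
stated bounds. Do the same for $\I-P$, obtaining $U',V'$. Then $C=(U\,|\,U')$
has inverse $\binom V{V'}$.
\end{proof}

This gives the reduction of locally simple matrices considered in \cite{DGLQ}.

\begin{corollary}\label{simple}
Let $A,B$ be matrices over $\B[x]$ with $ABA=A$. Suppose they have at most $n$
rows and columns, degree $\le d$, and a program of size $s$. There are
invertible $Q_1,Q_2$ with
$Q_1AQ_2=\bigl(\begin{smallmatrix}\I_r&0\\0&0\end{smallmatrix}\bigr)$, and the
matrices $Q_i^{\pm1}$ satisfy the bounds of Theorem \ref{bounds}.
\end{corollary}
\begin{proof}
Let $(U,V)$, $(U',V')$ and $(U'',V'')$ be bases, with their dual bases, for the
idempotents $BA$, $\I-BA$ and $\I-AB$. Take $Q_2=(U\,|\,U')$ and
$Q_1=\binom{VB}{V''}$. Their inverses are $\binom V{V'}$ and $(AU\,|\,U'')$.
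\end{proof}

If $A$ is a unimodular row and $AB=1$, this completes $A$ to an invertible
matrix.

\subsection{The algorithms}

We call $\B$ \emph{explicit} if ring operations, tests for zero, B\'ezout
relations and exact divisions are available. Each counts as one operation.

\begin{theorem}\label{algo}
Suppose that the degree bound $d$ is given and that $m\geq1$.
\begin{enumerate}
\item Over any field, a program as in Theorem \ref{bounds} is computed from a
program for $P$ with $(snd)^{O(1)}$ operations and random bits, with probability
of error at most $1/4$.
\item Over $\ZZ$, let $P$ be given by the list of its monomials. Such a program
is computed, with probability of error at most $1/4$, in time polynomial in $d$
and the bit length of the input.
\item Over an explicit B\'ezout domain, let $P$ be given by its coefficients. A
program for a conjugating matrix $C$ and its inverse is computed
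deterministically with $(nd)^{O(m)}$ operations. For fixed $m$, their
coefficients are computed with polynomially many operations.
\end{enumerate}
\end{theorem}
\begin{proof}
The program can be written down in polynomial time once we know the following.
\begin{itemize}
\item[(a)] The matrices $U_0,V_0$.
\item[(b)] The ranks $k$ and the gcds $b$ in the two uses of Lemma \ref{cramer}.
\item[(c)] The curves.
\item[(d)] The norms $\Nm_{f_p}(\gamma(c_j))$ and a B\'ezout relation between
them.
\end{itemize}
Items (a) and (d) are linear algebra over $\B$ and $\B[Z]$; over $\ZZ$ they take
polynomial bit time \cite{KB}. In (b), the rank is the largest $k$ for which the
determinant $\Delta$ of Lemma \ref{cramer} is nonzero.

1. Test these determinants on random curves with coefficients in $\{0,1\}$. By
\eqref{sz}, a degree $O(\log nd)$ suffices. We take $b=1$, and one more random
curve gives (c).

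2. The ranks are found in the same way. Let $\Delta=b\Delta_0$ with $\Delta_0$
primitive. On a first random curve $c_1$ we have $\Delta_0(c_1)\ne0$ with high
probability. The gcd of its coefficients has polynomial bit length, hence
polynomially many prime factors. Apply \eqref{sz} modulo each of these primes to
a second random curve $c_2$ of logarithmic degree. With high probability the
coefficients of $\Delta(c_1)$ and $\Delta(c_2)$ together have gcd $b$. The same
argument for $\gamma$ gives two curves for (c). They are taken of degree
$O(\log nd)$ as follows. For each of the prime factors, a random curve of this
degree fails with probability at most $1/2$. So with high probability each
factor is served by one of logarithmically many such curves. Gcd computations
sort the factors according to the first curve that serves them, and the Chinese
remainder theorem combines these curves into one.

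3. The polynomials in (b), and $\gamma$, have degree $(nd)^{O(1)}$ in $m+2$
variables. They can be expanded with $(nd)^{O(m)}$ operations. For (c) take the
single curve with coordinates $Z^{(D+1)^{i-1}}$, on which $\gamma$ keeps all its
coefficients. The proof of Theorem \ref{bounds} applies with $\ell=(D+1)^{m+2}$.
For fixed $m$, the resulting program has polynomial size and computes
polynomials of polynomial degree. Expand it, truncating at that degree.
\end{proof}

Part 1 uses randomness only to find curves on which polynomials given by
programs do not vanish. We do not know whether it can be made deterministic.
Over a general B\'ezout domain with $m$ unbounded, we have proved that a short
program exists, but not that it can be found in polynomial time.

\subsection{Earlier work}\label{secearlier}

The plan of Sections \ref{secmonic} and \ref{secsmall} goes back to Suslin: find
comaximal resultants, trivialize over each of them, and patch. Its effective
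versions \cite{FG,Can} obtain the relation between the resultants from an
effective Nullstellensatz in the remaining variables, which gives degrees
exponential in $m$. For a unimodular matrix with $k$ rows over an infinite
field, \cite{Can} reaches degree $(kd)^{O(m)}$. No right inverse is assumed
there, so that bound does not conflict with Corollary \ref{simple}. For
unimodular rows over a ring containing an infinite field, short lists of
comaximal resultants appear in \cite{LY,MY}. Here the relation between the
resultants is itself given by a p-construction, for all projective modules and
over all rings.

Several devices are borrowed. Lemma \ref{leftinv} is an explicit form of a
consequence of the Dedekind--Mertens lemma. The passage through one diagonal
entry at a time in Lemma \ref{detprim} follows Chistov \cite{Chi}. Lemma
\ref{glue} is the usual idempotent attached to a cover by two open sets. Step 1
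of Proposition \ref{echelon} is Mulmuley's leading term argument \cite{Mul}, and
the expression $E\Theta^{-1}$ for an orthogonal projection is a form of the
classical formulas of Kaplansky and of Kerzman and Stein. Over a field, the
vectors $u_i$ of Proposition \ref{second} form a Popov basis. Finally,
trivializing a bundle on affine space by extending it along projective lines is
a standard method in the theory of torsors; see \cite{Ces}.

\tableofcontents
\end{document}
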